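\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb{F}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\wC}{\widetilde{C}}
\newcommand{\wZ}{\widetilde{Z}}
\newcommand{\ov}{\overline}

\begin{document}

\title{Superstability, supersimplicity and the ring of scalars of simple Lie rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that an infinite simple Lie ring of positive characteristic whose theory is superstable or supersimple, of any rank, is a finite-dimensional Lie algebra over a definable field. The only model-theoretic hypothesis used is a descending chain condition up to finite index, so the theorem also holds in superrosy and in finite-dimensional theories. It fails for $\omega$-stable Lie rings of characteristic zero and for stable Lie rings of positive characteristic.
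\end{abstract}

Keywords: Lie ring, Largest ring of scalars, Bilinear map, Chain condition, Superstability, Supersimplicity

\section{Introduction}

This paper determines the simple Lie rings of positive characteristic in superstable, supersimple and finite-dimensional theories. Cherlin \cite{Ch} conjectured that infinite simple $\omega$-stable groups are algebraic. The corresponding problem for Lie rings asks whether a simple Lie ring with a tame theory is a finite-dimensional Lie algebra over a field. For finite Morley rank and characteristic zero the answer goes back to Zilber \cite{Z82}; see also Nesin \cite{N89}. In positive characteristic Rosengarten \cite{Ros} treated Morley rank at most $3$. Deloro and Tindzogho Ntsiri treated Morley rank $4$ in characteristic other than $2$ and $3$ \cite{DT1}, and then soluble rings \cite{DT2}. They also asked whether a weaker assumption than finite Morley rank would support the theory (\cite[Question 13]{DT1}, see \cite[\S1.2]{DT2}). Invitti \cite{Inv} took up this question in Wagner's finite-dimensional theories \cite{W20}. He dealt with characteristic zero and, assuming connectedness or NIP, with small dimensions. The existence of a simple ring of dimension $4$ is left open there. We know of no earlier result on simple Lie rings of positive characteristic and infinite rank.

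Our method starts from the work of Myasnikov and Sohrabi \cite{MS}, which builds on \cite{M90}. They study an $\omega$-stable ring through the largest commutative ring of scalars of its multiplication. They interpret this ring, split it into local rings, and use fields of representatives to turn the original ring into an algebra. In characteristic zero the scalars contain $\mathbb Q$, so infinite fields appear. In characteristic $p$ they need not appear, as Baudisch's group \cite{Bau} shows. We therefore apply the method first to a commutative ring generated by derivations, and then show that the resulting fields control the whole bracket.

Here are the results. A Lie ring $L$ has \emph{characteristic $p$} if $pL=0$. It is \emph{definably simple} if it is non-abelian and its only definable ideals are $0$ and $L$. Its \emph{centroid} is the ring of additive maps commuting with every $\ad x$. For simple $L$ this is the largest ring of scalars of the bracket. We call a definable abelian group \emph{almost artinian} if in no elementary extension does it have an infinite descending chain of definable subgroups, each of infinite index in its predecessor.

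\begin{thm}\label{main}
Let $L$ be an infinite definably simple Lie ring of characteristic $p>0$, definable in some structure. Suppose that its additive group is almost artinian. Then the centroid of $L$ is an infinite perfect field $\Gamma$, and $L$ is a finite-dimensional central simple Lie algebra over $\Gamma$. The field and its action are interpretable, with parameters, in the pure Lie ring $L$.
\end{thm}

The hypothesis holds in all superstable, supersimple, superrosy and finite-dimensional theories, because a definable subgroup of infinite index has smaller rank or dimension \cite{BL,W00,EKP,W20}. No restriction on $p$ is made. Finite Morley rank is a special case, but we assume neither a finite rank, nor stability, nor the existence of connected components.

\begin{thm}\label{superstable}
For an infinite simple Lie ring $L$ of positive characteristic, in the language of rings, the following are equivalent.
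\begin{enumerate}
\item $L$ is superstable.
\item $L$ is $\omega$-stable.
\item $L$ has finite Morley rank.
\item $L$ is a finite-dimensional Lie algebra over an algebraically closed field.
\end{enumerate}
\end{thm}

For $p>3$ these rings are therefore the algebras of classical, Cartan or Melikian type \cite{PS}.

\begin{thm}\label{pseudofinite}
Fix a prime $p$. An infinite ultraproduct of finite simple Lie rings of characteristic $p$ is supersimple if and only if, on a set in the ultrafilter, the factors have bounded dimension over their centroids.
\end{thm}

\begin{cor}\label{four}
In a finite-dimensional theory there is no definably simple Lie ring of positive characteristic and dimension $1$ or $2$, and none of characteristic $p>3$ and dimension $4$.
\end{cor}

\begin{rem}
Theorem~\ref{superstable} is false in characteristic zero, and it is false with ``stable'' in place of ``superstable''. Let $K$ be a differentially closed field, and put $[a,b]=ab'-a'b$. For $a\ne0$ the map $\ad a$ is surjective and has a non-zero kernel. So this Lie ring is simple, and it is not finite-dimensional over any field. It is $\omega$-stable in characteristic zero, and stable in characteristic $p$ by \cite{Sh}.
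\end{rem}

Section~\ref{classical} lists the results we quote. Section~\ref{bilinear} extracts an integer-valued dimension from the chain condition. Section~\ref{scalars} constructs fields of scalars and proves that certain bilinear maps have finite rank. In Section~\ref{lie} this gives a linear representation of any Lie ring with a suitable nilpotent ring of derivations, and we show that such a ring exists. The statements above are proved in Section~\ref{simple}.

\section{Some classical results}\label{classical}

\begin{thm}[Jacobson {\cite[Ch.~V, \S7]{Jac}}]\label{jacobson}
Let $A$ be an associative algebra over a field of characteristic $p$.
\begin{enumerate}
\item For $a,b\in A$ we have $[a^p,b]=(\ad a)^pb$, and $(a+b)^p-a^p-b^p$ is a sum of Lie monomials of degree $p$ in $a$ and $b$.
\item Let $\mathfrak g$ be a Lie subalgebra of $A$ closed under $p$-th powers, with an ordered basis. The unital algebra generated by $\mathfrak g$ is spanned by the ordered monomials in this basis with all exponents less than $p$.
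\end{enumerate}
\end{thm}

We also use the fact that in characteristic $p$ the $p$-th power of a derivation is a derivation.

\begin{thm}[Chevalley, see {\cite[Ch.~I]{Se}}]\label{chevalley}
Forms of positive degree over $\F_p$ have a non-trivial common zero if the number of variables exceeds the sum of the degrees.
\end{thm}

It follows, by choosing basis vectors one at a time, that a given number of forms of given positive degrees vanish on a common subspace of any prescribed dimension, once there are enough variables.

\begin{thm}[Posner, Rowen \cite{Row}]\label{posner}
Let $R$ be a prime ring with a polynomial identity, $Z$ its centre and $F$ the field of fractions of $Z$. Then $R\otimes_ZF$ is a finite-dimensional central simple $F$-algebra.
\end{thm}

\begin{thm}[Macintyre, Cherlin and Shelah \cite{CS}]\label{fields}
An infinite superstable field is algebraically closed.
\end{thm}

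\begin{thm}[Deloro and Tindzogho Ntsiri \cite{DT1}]\label{rankfour}
There is no simple Lie ring of Morley rank $4$ in characteristic other than $2$ and $3$.
\end{thm}

\section{Bilinear maps of almost artinian groups}\label{bilinear}

Until Section~\ref{simple} we work in a sufficiently saturated structure, with imaginaries and parameters, and $L$ is as in Theorem~\ref{main}. All groups are abelian and killed by $p$. Groups, Lie rings, modules, sections, and the additive maps and actions between them are definable. Objects described as generated or spanned by a set are not assumed definable. We write $A\lesssim B$ if $A\cap B$ has finite index in $A$.

\subsection{A dimension}

For an almost artinian group $G$ define the ordinal
$$\ell(G)=\sup\{\ell(A)+1 : A\le G\text{ has infinite index}\}.$$
Thus $\ell(G)=0$ exactly when $G$ is finite. This is a version of Gulliksen's length \cite{Gul}, and we use it as Berline and Lascar \cite{BL} use the $U$-rank. In the next lemma $\oplus$ is the natural sum of ordinals.

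\begin{lem}\label{length}
Let $A\le G$. Then $G$ is almost artinian if and only if $A$ and $G/A$ are, and in that case
$$\ell(A)+\ell(G/A)\le\ell(G)\le\ell(A)\oplus\ell(G/A).$$
\end{lem}

\begin{proof}
If $X\le Y\le G$ and $[Y:X]$ is infinite, then $[Y\cap A:X\cap A]$ or $[Y+A:X+A]$ is infinite. This gives the first assertion and, by induction on $\ell(G)$, the right inequality. The left one follows by induction on $\ell(G/A)$, applied to the subgroups containing $A$.
\end{proof}

Fix $\alpha$ with $\omega^\alpha\le\ell(L)<\omega^{\alpha+1}$. Call $G$ \emph{admissible} if it is almost artinian and $\ell(G)<\omega^{\alpha+1}$. In that case let $\dim G$ be the integer $d$ with $\omega^\alpha d\le\ell(G)<\omega^\alpha(d+1)$. By Lemma~\ref{length}, admissibility is preserved by subgroups, quotients and extensions, and
$$\dim G=\dim A+\dim G/A.$$
Linear dimension over a field $K$ is written $\dim_K$.

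An admissible group is \emph{small} if its dimension is $0$, and \emph{large} otherwise. Small groups may be infinite. An admissible group is \emph{homogeneous} if all its small quotients are finite. So a small homogeneous group is finite. Quotients and finite sums of homogeneous groups are homogeneous, and so is any group commensurable with a homogeneous one.

Every admissible $G$ has a homogeneous subgroup $A$ with $\dim A=\dim G$: among the subgroups of full dimension take one of least length. Every homogeneous $B\le G$ then satisfies $B\lesssim A$.

\subsection{Bilinear maps with finite rows}

\begin{lem}\label{uniform}
In a uniformly definable family of subgroups of an almost artinian group, the finite indices are bounded, and there is no infinite ascending chain with all successive indices infinite.
\end{lem}

\begin{proof}
If the finite indices were unbounded, we could choose members $G_1,G_2,\dots$ such that the successive indices of the groups $G_1\cap\dots\cap G_i$ all exceed any given number. An ascending chain as in the statement gives arbitrarily long descending chains with infinite indices. In both cases compactness contradicts the chain condition.
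\end{proof}

Hence, if $\beta:A\times B\to C$ is biadditive and $B$ is almost artinian, the subgroup $\{a:\beta(a,B)\text{ is finite}\}$ is definable. The next lemma is a form of the symmetry of almost centralizers; compare \cite{Hem,DW}.

\begin{lem}\label{symmetry}
Let $\beta:A\times B\to C$ be biadditive, with $\beta(a,B)$ finite for all $a$. Then $\beta(A,B')$ generates a finite group for some $B'\le B$ of finite index. If also $\beta(A,b)$ is finite for all $b$, then $\beta(A,B)$ generates a finite group.
\end{lem}

\begin{proof}
By compactness the orders $|\beta(a,B)|$ are bounded. Suppose that there is no such $B'$. Choose inductively $a_i\in A$ and $b_i\in B$ with $\beta(a_j,b_i)=0$ for $j<i$ and
$$\beta(a_i,b_i)\notin C_i=\sum_{j<i}\beta(a_j,B).$$
Take an abstract linear form $f_i:C\to\F_p$ vanishing on $C_i$ with $f_i(\beta(a_i,b_i))=1$.

Fix $n$ and let $M_i=(f_j(\beta(a_i,b_k)))_{j,k\le n}$. The $(i,i)$ entry of $M_i$ is $1$, and its $(j,k)$ entry is $0$ if $j>i$ or $k>i$. We can therefore choose $\varepsilon_n,\dots,\varepsilon_1\in\F_p$ in turn so that each lower right corner of $\sum\varepsilon_iM_i$ is invertible. Then $|\beta(\sum\varepsilon_ia_i,B)|\ge p^n$, a contradiction for large $n$. The last assertion follows by adding coset representatives of $B'$.
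\end{proof}

\subsection{Almost centralizers}

Let an admissible Lie ring $H$ act on an admissible group $V$. Put
$$\wC_V(H)=\{v\in V: Hv\text{ is finite}\},\qquad \wZ(H)=\wC_H(H).$$
The group $\wC_V(H)$ is definable. It is a submodule, since $H(hv)\subseteq h(Hv)+Hv$. It does not change if $H$ is replaced by a subring of finite index. Similarly $\{h\in H:hV\text{ is finite}\}$ is a definable ideal.

We say that $H$ is \emph{virtually nilpotent on $V$} if a subring of finite index acts nilpotently on $V$. This property passes to sections and extensions of modules.

\begin{lem}\label{vn}
Suppose that $H$ is homogeneous.
\begin{enumerate}
\item Every small submodule lies in $\wC_V(H)$. If $W=\wC_V(H)$ is small, then $\wC_{V/W}(H)=0$.
\item $H$ is virtually nilpotent on $V$ if and only if $\wC_U(H)\neq0$ for every non-zero section $U$ of the module $V$.
\item If $H$ is virtually nilpotent on $V$ and $V$ is large, then $\wC_V(H)$ is large.
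\end{enumerate}
\end{lem}

\begin{proof}
The group $Hv$ is homogeneous, so it is finite as soon as it is small. This gives (1).

In (2) the condition is clearly necessary. Assume it, and define $V_0=0$ and $V_{i+1}/V_i=\wC_{V/V_i}(H)$. By (1), each step is large or reaches $V$. So we may assume $V=\wC_V(H)$. By Lemma~\ref{symmetry}, the ideal $I=\{h:hV\text{ is finite}\}$ has finite index and $IV$ generates a finite submodule. The annihilator of this submodule in $I$ has finite index and acts nilpotently.

Statement (3) follows from (1) and (2).
\end{proof}

Suppose that $H$ is homogeneous and not virtually nilpotent on $V$. Consider pairs $(H_1,U)$, where $H_1$ is a subring of finite index and $U$ is a non-zero $H_1$-section of $V$ with $\wC_U(H_1)=0$. Such a $U$ is large. We call the pair a \emph{minimal section} if $\dim U$ is least possible. It remains a minimal section when we pass to a subring of finite index and to a non-zero submodule for that subring.

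\begin{lem}\label{schur}
If $(H_1,U)$ is a minimal section, then an endomorphism of $U$ that commutes with a subring of finite index in $H_1$ is zero or injective.
\end{lem}

\begin{proof}
Its kernel and image are submodules for that subring. If the kernel is non-zero, it has dimension $\dim U$. Then the image is small, hence zero by Lemma~\ref{vn}(1).
\end{proof}

\begin{lem}\label{homring}
Every admissible Lie ring $G$ has a homogeneous subring of the same dimension.
\end{lem}

\begin{proof}
Let $A$ be a homogeneous subgroup of full dimension. For every $g\in G$ the group $[g,A]$ is homogeneous, so $[g,A]\lesssim A$. By the Jacobi identity the definable group $G^*=\{v:[G,v]\lesssim A\}$ is an ideal. Lemma~\ref{symmetry}, applied to $G\times A\to G/A$, gives $A\lesssim G^*$. Applied to $G^*\times G^*\to G/A$, it gives $[G^*,G^*]\subseteq A'$ for some finite extension $A'$ of $A$. Then $G^*\cap A'$ is a subring commensurable with $A$.
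\end{proof}

\section{Rings of scalars}\label{scalars}

\subsection{Fields generated by commuting operators}

We begin with a variant of Zilber's field theorem, close to those in \cite{W20}. Associative rings generated by operators are taken with a unit.

\begin{lem}\label{field}
Let $T$ be an infinite homogeneous group of commuting endomorphisms of an admissible group $U$, and let $R$ be the ring generated by $T$. Suppose that every non-zero element of $R$ is injective. Then $R$ is a large definable perfect field acting definably on $U$, and $R=c_1T+\dots+c_rT$ for some $c_i\in R$.
\end{lem}

\begin{proof}
The finite sums $\sum r_iT$ with $r_i\in R$ are homogeneous, and they embed in $U$ by evaluation at a non-zero vector. Choose one of them, $X$, of maximal dimension. For $0\ne r\in R$ the groups $X+rX$, $X$ and $rX$ are homogeneous of the same dimension. So $rX$ is commensurable with $X$.

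Let $K$ be the field of fractions of $R$. Then $kX$ is commensurable with $X$ for every $k\in K^\times$, so every element of $K$ is a quotient of two elements of $X$. Hence $K$ is interpretable. Apply Lemma~\ref{symmetry} to the multiplication $K\times X\to K/X$. It gives $0\ne x\in X$ with $K=Kx\lesssim X$. So $X$ has finite index in $K$, and $K$ is large and homogeneous.

A subring $S$ of finite index in $K$ equals $K$, since some $0\neq s\in S$ annihilates $K/S$, and then $K=sK\subseteq S$. This applies to $R$. It also applies to $K^p$, which has the same dimension as $K$. Finally, each of the finitely many coset representatives of $X$ lies in some $cT$.
\end{proof}

The next proof follows the passage to local rings and fields of representatives in \cite{MS}.

\begin{prop}\label{weights}
Let $T_0$ be a homogeneous group of commuting endomorphisms of an admissible group $V$, and suppose that it is not virtually nilpotent on $V$. There are a subgroup $T_1\le T_0$ of finite index and a power $q$ of $p$ such that, for the group $T=\{t^q:t\in T_1\}$, we have a decomposition
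$$V=V_0\oplus V_1\oplus\dots\oplus V_s,\qquad s\ge1,$$
with the following properties.
\begin{enumerate}
\item $TV_0=0$.
\item For $i\ge1$, $V_i$ is a non-zero finite-dimensional vector space over a large definable perfect field $K_i$, and $T$ acts on it through an additive map $\lambda_i:T\to K_i$.
\item For $i\ge1$, $\lambda_i(T)$ generates the ring $K_i$, and $K_i$ is a finite sum of groups $c\lambda_i(T)$ with $c\in K_i$.
\end{enumerate}
\end{prop}

\begin{proof}
Build an ascending chain of submodules as follows. In the current quotient take the almost centralizer of $T_0$ if it is non-zero. Otherwise take a non-zero submodule of least dimension. Factors of the second kind are large, and a small factor of the first kind cannot be followed by another of the first kind. So the chain reaches $V$. By Lemma~\ref{vn} there is a factor of the second kind, and some $T_1$ of finite index acts nilpotently on all factors of the first kind. Refine these to factors killed by $T_1$.

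Let $R$ be the ring generated by $T_1$ on $V$. On a factor of the second kind, $T_1$ has infinite image, and each element of $R$ is zero or injective by the argument of Lemma~\ref{schur}. So $R$ induces an infinite field there, by Lemma~\ref{field}. On the other factors it induces $\F_p$. Thus a finite product of maximal ideals of $R$ is zero. It follows that $R$ is a finite product of local rings $R_i$ with nilpotent maximal ideals, and its idempotents split $V$ into definable summands $V_i$. Let $V_0$ be the summand with residue field $\F_p$, or zero if there is none.

For large $q$, the ring endomorphism $r\mapsto r^q$ of $R_i$ has the maximal ideal as its kernel. Its image is a field $K_i$, generated by the $q$-th powers of the elements of $T_1$. These powers vanish on $V_0$. For $i\ge1$ apply Lemma~\ref{field} to their action on $V_i$. Finally $\dim_{K_i}V_i\le\dim V$, since $K_i$ is large.
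\end{proof}

\subsection{Bilinear maps of finite rank}

The following lemma is pure algebra, and no definability is assumed in it. Operators with commutators of bounded rank are also studied in \cite{KP}.

\begin{lem}\label{almostlinear}
Let $K$ be a perfect field of characteristic $p$, $D$ a $K$-vector space and $\xi:K\to D$ an additive map. For $u\in K$ put $\gamma_u(a)=\xi(ua)-u\xi(a)$, and let $D_u$ be the span of $\gamma_u(K)$. If the numbers $\dim_KD_u$ are bounded, then $\xi(K)$ spans a finite-dimensional space.
\end{lem}

\begin{proof}
Factor out a finite-dimensional subspace of $D$ so as to make $m=\max_u\dim_KD_u$ as small as possible. Fix $v,w\in K$ and put $D'=D_v+D_w$. By the choice of $m$, there is $u$ such that $D_u$ has an $m$-dimensional image in $D/D'$. Since $\gamma_{u+w}=\gamma_u+\gamma_w$, the space $D_{u+w}$ has the same image. Hence $D_u\cap D_v=D_{u+w}\cap D_v=0$.

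Expanding both sides shows that
$$\gamma_v(ua)-u\gamma_v(a)=\gamma_u(va)-v\gamma_u(a).$$
This vector lies in $D_v\cap D_u$, so it is zero. The same holds with $u+w$ in place of $u$. Subtracting gives $\gamma_v(wa)=w\gamma_v(a)$.

Thus every $\gamma_v$ is $K$-linear. Therefore $\delta(v)=\gamma_v(1)=\xi(v)-v\xi(1)$ satisfies $\delta(vw)=v\delta(w)+w\delta(v)$. A derivation of a perfect field of characteristic $p$ is zero. So $\xi(K)\subseteq K\xi(1)$ in the quotient.
\end{proof}

\begin{prop}\label{finiterank}
In the notation of Proposition~\ref{weights}, put $K=K_1$ and $\nu=\lambda_1$. Let $\beta:V\times V\to K$ be a biadditive map with
\begin{equation}\label{leibniz}
\beta(ta,b)+\beta(a,tb)=\nu(t)\beta(a,b)\qquad(t\in T).
\end{equation}
Then the maps $\beta(a,\cdot)$, $a\in V$, span a finite-dimensional $K$-space.
\end{prop}

\begin{proof}
The conclusion says that the matrix $(\beta(a,b))_{a,b}$ has finite rank. This condition is symmetric in the two variables, and it may be checked on each block $V_i\times V_j$. The block $V_0\times V_0$ is zero by \eqref{leibniz}. So we restrict $\beta$ to $V_i\times V_j$ with $i\ge1$. Put $K_0=\F_p$ and $\lambda_0=0$.

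Let $D$ be the space of all definable biadditive maps $V_i\times V_j\to K$ satisfying \eqref{leibniz}. Three fields act on $D$: the field $K_i$ through the first variable, $K_j$ through the second, and $K$ through the values. We regard them as distinct even if $i$, $j$ and $1$ are not. The three actions commute, and $\lambda_j(t)=\nu(t)-\lambda_i(t)$ on $D$. Multiplying two such relations gives
$$\nu(s)\lambda_i(t)+\nu(t)\lambda_i(s)=\nu(s)\nu(t)+\lambda_i(s)\lambda_i(t)-\lambda_j(s)\lambda_j(t).$$
Put $x(t)=\lambda_i(t)\beta$ and $E=K\beta+K_i\beta+K_j\beta$. Then $E$ is an admissible group, and
\begin{equation}\label{quadratic}
\nu(s)x(t)+\nu(t)x(s)\in E\qquad(s,t\in T).
\end{equation}

Write $K=c_1\nu(T)+\dots+c_r\nu(T)$ with $c_1=1$. For $k\in K^n$, let $D(k)$ be the $K$-span of the vectors
$$y=\sum_lk_lx(s_l),\qquad\text{where } s_l\in T\text{ and }\sum_lk_l\nu(s_l)=0.$$
For such a $y$, \eqref{quadratic} gives $\nu(t)y\in\sum_lk_lE$ for all $t$. Hence $D(k)$ is contained in the admissible group $\sum_{h,l}c_hk_lE$. As $K$ is large,
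$$\dim_KD(k)\le nr\dim E.$$

The formula $\xi(\sum c_l\nu(s_l))=\sum c_lx(s_l)$ defines an additive map $\xi:K\to D/D(c)$. For $u,a\in K$, the vector $\xi(ua)-u\xi(a)$ lies in the image of $D(c,-uc)$, whose linear dimension is at most $2r^2\dim E$. Lemma~\ref{almostlinear} now shows that $x(T)$ spans a finite-dimensional $K$-space.

Since $K_i$ is a finite sum of groups $c\lambda_i(T)$, the set $K_i\beta$ also spans a finite-dimensional $K$-space. If $e_1,\dots,e_m$ is a $K_i$-basis of $V_i$, then $\beta(\sum a_le_l,\cdot)=\sum(a_l\beta)(e_l,\cdot)$. The proposition follows.
\end{proof}

\section{Admissible Lie rings}\label{lie}

\subsection{Linear representations}

Let $N$ be an admissible Lie ring of endomorphisms of a group $V$. Let $N^{(k)}$ be the group generated by the $n^{p^i}$ with $n\in N$ and $i\le k$, and put $\widehat N=\bigcup_kN^{(k)}$. By Theorem~\ref{jacobson}(1), we have $[\widehat N,\widehat N]\subseteq N$, and taking $p$-th powers is additive on $\widehat N$ modulo $N$. By induction on $k$, the map $n\mapsto n^{p^k}$ induces a surjective homomorphism
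\begin{equation}\label{pclosure}
N\to N^{(k)}/N^{(k-1)}.
\end{equation}
So $N^{(k)}$ consists of the sums $n_0+n_1^p+\dots+n_k^{p^k}$, and it is a definable admissible Lie ring. The ring $\widehat N$ is closed under $p$-th powers.

\begin{lem}\label{commuting}
Let $N$ be a homogeneous nilpotent Lie ring of endomorphisms of an admissible group $V$. If $N$ is not virtually nilpotent on $V$, then $\widehat N$ contains a homogeneous group of commuting endomorphisms that is not virtually nilpotent on $V$.
\end{lem}

\begin{proof}
Passing to a subring of finite index, take a minimal section $(N,U)$. Bars denote images in $\End(U)$. Let $q=p^k$, with $k\ge2$, be at least the class of $N$, and let $C$ be the centralizer of $N$ in $N^{(k)}$. Then $C$ is commutative and contains $n^q$ for every $n\in N$. We claim that $\ov C$ is large.

The ring $\ov N$ is large, homogeneous and nilpotent. By Lemmas~\ref{vn}(3) and~\ref{homring}, $\wZ(\ov N)$ contains a large homogeneous subring $A$. Its derived subring is finite by Lemma~\ref{symmetry}. After passing to finite index, we may assume that the derived subring $A'$ is central in $A$. Every non-zero element of $A$ is injective by Lemma~\ref{schur}.

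For $a,b\in A$, Theorem~\ref{jacobson}(1) gives
$$(a+b)^q=a^q+b^q+\varepsilon[a,b]^{q/p},$$
where $\varepsilon=1$ if $p=2$ and $\varepsilon=0$ otherwise. Thus $a\mapsto a^q$ is additive modulo the finite group $\{c^{q/p}:c\in A'\}$. If $\ov C$ were small, this map would take only finitely many values, because $A$ is homogeneous. But centralizers have finite index in $A$, so $A$ contains an infinite commutative abstract subgroup. On that subgroup the map is additive and injective. This proves the claim.

Let $T_0\le C$ be homogeneous of full dimension. Then $\ov{T_0}$ is infinite, and its non-zero elements are injective by Lemma~\ref{schur}. So $T_0$ is not virtually nilpotent on $V$.
\end{proof}

\begin{prop}\label{linear}
Let $H$ be an admissible Lie ring. Suppose that some homogeneous nilpotent Lie ring of derivations of $H$ is not virtually nilpotent on $H$. Then there are a large definable field $K$ and a finite-dimensional $K$-space $W$ of definable additive maps $H\to K$ such that $W$ contains a surjection and $W\circ\ad x\subseteq W$ for all $x\in H$.
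\end{prop}

\begin{proof}
Apply Lemma~\ref{commuting} and Proposition~\ref{weights} with $V=H$. The resulting group $T$ consists of derivations. Put $K=K_1$ and $\nu=\lambda_1$. Let $\varphi:H\to K$ be the projection to $V_1$ followed by a non-zero linear form, so that $\varphi t=\nu(t)\varphi$. Let $D$ be the $K$-space of all definable additive maps $H\to K$. Endomorphisms of $H$ act on $D$ on the right, $K$-linearly.

The map $\beta(a,b)=\varphi([a,b])$ satisfies \eqref{leibniz}. By Proposition~\ref{finiterank}, the span $D_1$ of the maps $\varphi\ad a$ is finite-dimensional. It is $T$-invariant, because $(\ad a)t=t\ad a-\ad(ta)$.

Put $P=\widehat{\ad H}$. We show that $\varphi P$ also spans a finite-dimensional space. For $y\in P$ and $t\in T$ we have $[y,t]\in\ad H$, by Theorem~\ref{jacobson}(1). Hence
$$\varphi yt-\nu(t)\varphi y=\varphi[y,t]\in D_1.$$
Let $\mathfrak a$ be the commutative $K$-algebra, without an adjoined unit, generated by the operators $t-\nu(t)$ on $D$. Then $\varphi y\,\mathfrak a\subseteq D_1$. The image of $\mathfrak a$ in $\End_K(D_1)$ is finite-dimensional, so there are $e\in\mathfrak a$ and $m$ with $D_1(1-e)\mathfrak a^m=0$. Now $\varphi ye\in D_1$, while $\varphi y(1-e)$ is killed by $\mathfrak a^{m+1}$. Fix a power $q>m$ of $p$. Since $(t-\nu(t))^q=t^q-\nu(t)^q$, we obtain $\varphi P\subseteq D_1+D_2$, where
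$$D_2=\{f\in D: ft^q=\nu(t)^qf\text{ for all }t\in T\}.$$
Let $f_1,\dots,f_n\in D_2$ be linearly independent. The image of $(f_1,\dots,f_n):H\to K^n$ is invariant under the ring generated by the $\nu(t)^q$. This ring is $K$, as $K$ is perfect. So the image is a subspace, and by independence it is $K^n$. Thus $n\le\dim H$, and $D_2$ is finite-dimensional.

Let $\mathfrak g$ be the $K$-span of the operators induced by $P$ on $D$. It is a Lie algebra closed under $p$-th powers. We have shown that the annihilator of $\varphi$ in $\mathfrak g$ has finite codimension, say $r$. Order a basis of $\mathfrak g$ so that it begins with a basis of this annihilator. By Theorem~\ref{jacobson}(2), the $\mathfrak g$-module $W$ generated by $\varphi$ has linear dimension at most $p^r$.
\end{proof}

\subsection{Existence of nilpotent subrings}

The next statement plays the part of Reineke's theorem that minimal groups are abelian.

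\begin{prop}\label{reineke}
Let $H$ be an infinite homogeneous Lie ring in which every subring is small or of finite index. Then $\wZ(H)\ne0$.
\end{prop}

\begin{proof}
Suppose that $\wZ(H)=0$, and identify $H$ with $\ad H$.

Every non-zero definable derivation $d$ has a small kernel, and hence an image of finite index. Indeed, its kernel is a subring. If this had finite index, then $\ad(dy)=[d,\ad y]$ would have finite image for every $y$, giving $d=0$. In particular $C_H(x)$ is small for $x\ne0$.

\medskip\noindent\emph{Case 1: $H^{(1)}/H$ is infinite.}
By \eqref{pclosure} this quotient is homogeneous, hence large. Fix $x\ne0$. The subring $E=\{d\in H^{(1)}:dx=0\}$ is large, because $\dim H^{(1)}>\dim H$. Moreover $[E,E]\subseteq E\cap H=C_H(x)$, which is small. Let $N$ be a large homogeneous subring of $E$. Then $\wZ(N)=N$, so by Lemma~\ref{vn} we may take $N$ nilpotent. No non-zero element of $N$ is nilpotent on $H$. Therefore Proposition~\ref{linear} applies.

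Let $\psi:H\to W^*$ be the evaluation map. For each $z\in H$ there is a $K$-linear operator $\rho(z)$ on $W^*$ with $\psi([z,y])=\rho(z)\psi(y)$. The kernel of $\psi$ is an ideal of infinite index. It is therefore small, and so zero by Lemma~\ref{vn}(1).

Choose a subgroup $A\le H$ of finite index such that the span $S$ of $\psi(A)$ has least linear dimension, and take $0\ne z\in A$. The group $[z,A]\cap A$ has finite index, so its image also spans $S$. Hence $S\subseteq\rho(z)S$, and $\rho(z)$ is injective on $S$. But $0\neq\psi(z)\in S$ and $\rho(z)\psi(z)=\psi([z,z])=0$. This is a contradiction.

\medskip\noindent\emph{Case 2: $H^{(1)}/H$ is finite.}
If $x^p\in H$, then $x^{p^k}\in H^{(k-1)}$. So by \eqref{pclosure} all the quotients $H^{(k)}/H$ are finite. Consider the type-definable set
$$\Sigma=\{x\in H: x^{p^k}\in H\text{ for all }k\}.$$
On a finite subgroup of $H$, the condition $x^{p^k}\in H$ is the vanishing of $\dim_{\F_p}H^{(k)}/H$ forms of degree $p^k$ in the coordinates of $x$. By Theorem~\ref{chevalley} and compactness, $\Sigma$ contains arbitrarily large finite subgroups.

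Let $0\ne x\in\Sigma$. We have
$$\ker x^{n+1}/\ker x^n\cong C_H(x)\cap x^nH,$$
and $x^nH$ has finite index in $H$. If $C_H(x)$ were infinite, the centralizers $C_H(x^{p^k})$ would form an ascending chain with infinite indices, contrary to Lemma~\ref{uniform}. So $C_H(x)$ is finite. It contains all the $x^{p^k}$, and therefore some positive power of $x$ is idempotent. By compactness there is one $m\ge1$ such that $x^m$ is idempotent for every $x\in\Sigma$.

Take a subgroup $Y\subseteq\Sigma$ of order $p^d$ with $d(p-1)>m$. Every monomial of degree $m$ has sum zero over $\F_p^d$, so
$$\sum_{x\in Y}x^m=0.$$
On the other hand, the images of the idempotents $x^m$, $0\ne x\in Y$, intersect in a subgroup of finite index. The sum acts on this subgroup as $p^d-1=-1$. Since $H$ is infinite, this is a contradiction.
\end{proof}

\begin{prop}\label{engel}
The ring $L$ has a homogeneous nilpotent subring that is not virtually nilpotent on $L$.
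\end{prop}

\begin{proof}
First let $H$ be a homogeneous subring with $\dim H=\dim L$. Then
$$\wC_L(H)=\{v:[L,v]\text{ is small}\},$$
and this is an ideal of $L$. If it were non-zero, it would be $L$. Lemma~\ref{symmetry} would then give $\wZ(L)\ne0$, hence $\wZ(L)=L$, and $[L,L]$ would generate a finite non-zero ideal. This is impossible. So $H$ is not virtually nilpotent on $L$.

Now let $H$ be a homogeneous subring of least dimension that is not virtually nilpotent on $L$. It is large. It suffices to show that $H$ is virtually nilpotent on itself, for then a subring of finite index is as required. Suppose not, and take a minimal section $(H_1,U)$ of the module $H$.

Let $B\le H$ be a homogeneous subring whose dimension is maximal subject to $\dim B<\dim H$. By Lemma~\ref{homring}, every subring of infinite index in $H$ has dimension at most $\dim B$. By the choice of $H$, the ring $B$ is virtually nilpotent on $L$, and so on $H/B$ and on $U$. The subring
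$$\{h\in H:[B,h]\lesssim B\}$$
is the preimage of the large group $\wC_{H/B}(B)$. It therefore has finite index. We shrink $H_1$ to lie in it, and replace $B$ by $B\cap H_1$.

Now $\wC_U(B)$ is non-zero. It is an $H_1$-submodule, since $B(hu)\subseteq h(Bu)+[B,h]u$. Replace $U$ by it, and put $I=\{h\in H_1:hU\text{ is finite}\}$. Lemma~\ref{symmetry} shows that $B\lesssim I$, and that the submodule $\wC_U(I)$ has finite index in $U$. Replace $U$ by this submodule, which does not change $I$. By the same lemma $IU$ generates a finite submodule, and this is zero because $\wC_U(H_1)=0$.

Thus $I$ is the kernel of the action on $U$. It has infinite index, so $\dim I=\dim B$, and $H_1/I$ satisfies the hypotheses of Proposition~\ref{reineke}. Hence there is $h\in H_1\setminus I$ with $[h,H]\lesssim I$. By Lemma~\ref{schur}, $h$ is injective on $U$.

Let $q\ge\dim H$ be a power of $p$, and consider the derivation $\delta=(\ad h)^q$ of $H$. The dimensions of the groups $(\ad h)^nH$ are constant for $n\ge q$. Hence $\ker\delta+\delta H$ has dimension $\dim H$. Let $C$ be a homogeneous subring of $H_1\cap\ker\delta$ of full dimension. Since $\delta H\lesssim I$, the group $C+I$ has finite index in $H_1$. Therefore $\wC_U(C)=0$, and $C$ is not virtually nilpotent on $L$.

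The choice of $H$ now gives $\dim C=\dim H$, so $\delta H$ is small. But $\delta$ is injective on the large section $U$ of $H$. This contradiction completes the proof.
\end{proof}

\section{Simple Lie rings}\label{simple}

\noindent\emph{Proof of Theorem~\ref{main}.}
Definable simplicity is preserved in elementary extensions, so we first work in a sufficiently saturated one. Propositions~\ref{engel} and~\ref{linear} give a field $K$ and a non-zero finite-dimensional $K$-space $W$ of definable maps $L\to K$, invariant under $\ad L$. Replace $W$ by a minimal non-zero invariant subspace. The common kernel of $W$ is a proper definable ideal, so it is zero.

Consequently the ring $R$ generated by $\ad L$ acts faithfully on $W$. Its $K$-span in $\End_K(W)$ acts irreducibly, so this span is a simple algebra. Hence $R$ is prime and satisfies a polynomial identity. Let $Z$, $F$ and $A=R\otimes_ZF$ be as in Theorem~\ref{posner}.

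The kernel and image of an element of $Z$ are definable ideals. So the non-zero elements of $Z$ are bijective on $L$. Thus $L$ is a Lie algebra over $F$ and an $A$-module. Every element of $A$ is definable, with parameters, in the pure ring $L$. The map $\ad:L\to A$ is $F$-linear and injective, so $\dim_FL$ is finite.

Since $A$ is simple, $L$ is a direct sum of isomorphic simple $A$-modules, and these are ideals. If there were two summands $I_1$ and $I_2$, then $\ad I_1$ would kill $I_2$, and hence all of $L$. This is impossible. So $L$ is a simple $A$-module, and $[L,L]$ generates $L$. The centroid $\Gamma=\End_A(L)$ is therefore a division ring. It is commutative, because
$$\gamma\gamma'[x,y]=[\gamma x,\gamma'y]=\gamma'\gamma[x,y].$$
By the density theorem $A=\End_\Gamma(L)$. So $\Gamma=F$, and $L$ is central simple over $\Gamma$.

We interpret $\Gamma$ through its values on a finite set, as in \cite{M90}. Take a $\Gamma$-basis $x_1,\dots,x_n$ of $L$, and elements $a_k\in A$ with $a_kx_1=x_k$ and $a_kx_l=0$ for $l\ne1$. The line $\Gamma x_1=a_1L$ is definable. For $u=\gamma x_1$ and $v\in L$, the element $\gamma v$ is the unique $w$ such that
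$$[w,x_k]=[v,a_ku]\qquad(k=1,\dots,n).$$
This interprets $\Gamma$ together with its action. The field is infinite because $L$ is. Its subfield $\Gamma^p$ has the same length as $\Gamma$, and so has finite index. Hence $\Gamma$ is perfect.

Finally, central simplicity means that the products of at most $n^2$ of the operators $\ad x_k$ span $\End_\Gamma(L)$. So the existence of parameters for which our formulas make $L$ a central simple $n$-dimensional algebra over a perfect field is a first-order statement. It therefore holds in the original ring as well, and the field so defined is its centroid.
\qed

\medskip
\noindent\emph{Proof of Theorem~\ref{superstable}.}
Assume (1). By Theorem~\ref{main}, $L$ is finite-dimensional over an infinite interpretable field, which is algebraically closed by Theorem~\ref{fields}. This is (4). If (4) holds, the structure constants interpret $L$ in a pure algebraically closed field, giving (3). The implications $(3)\Rightarrow(2)\Rightarrow(1)$ hold for every structure in a countable language.
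\qed

\medskip
\noindent\emph{Proof of Theorem~\ref{pseudofinite}.}
The ultraproduct is definably simple by \L o\'s's theorem. If it is supersimple, it has some finite dimension $n$ over an interpretable field, by Theorem~\ref{main}. Then almost all factors are $n$-dimensional algebras over a field, and that field lies in their centroid. Conversely, if the dimensions are bounded, the ultraproduct is interpretable in a pseudofinite field. Pseudofinite fields are supersimple \cite{W00}.
\qed

\medskip
\noindent\emph{Proof of Corollary~\ref{four}.}
Let $L$ be infinite and definably simple of positive characteristic. By Theorem~\ref{main}, its dimension in the sense of the theory is $n$ times that of $\Gamma$, where $n=\dim_\Gamma L$. Simplicity forces $n\ge3$. If the dimension of $L$ is $4$, then $n=4$. As $L$ is central simple, extending scalars gives a simple Lie algebra of dimension $4$ over the algebraic closure of $\Gamma$. This is a simple Lie ring of Morley rank $4$, which Theorem~\ref{rankfour} excludes for $p>3$.
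\qed

\begin{thebibliography}{99}

\bibitem{Bau} A. Baudisch, A new uncountably categorical group, \emph{Trans. Amer. Math. Soc.} 348 (1996).

\bibitem{BL} C. Berline and D. Lascar, Superstable groups, \emph{Ann. Pure Appl. Logic} 30 (1986).

\bibitem{Ch} G. Cherlin, Groups of small Morley rank, \emph{Ann. Math. Logic} 17 (1979).

\bibitem{CS} G. Cherlin and S. Shelah, Superstable fields and groups, \emph{Ann. Math. Logic} 18 (1980), 227--270.

\bibitem{DT1} A. Deloro and J. Tindzogho Ntsiri, Simple Lie rings of Morley rank 4 (The Spanish Inquisition), \emph{J. Algebra} (2024).

\bibitem{DT2} A. Deloro and J. Tindzogho Ntsiri, Soluble Lie rings of finite Morley rank, \emph{Model Theory} 4 (2025), 163--175.

\bibitem{DW} J. Dobrowolski and F. O. Wagner, On $\omega$-categorical groups and rings of finite burden, \emph{Israel J. Math.} 236 (2020), 801--839.

\bibitem{EKP} C. Ealy, K. Krupi\'nski and A. Pillay, Superrosy dependent groups having finitely satisfiable generics, \emph{Ann. Pure Appl. Logic} 151 (2008).

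\bibitem{Gul} T. H. Gulliksen, A theory of length for Noetherian modules, \emph{J. Pure Appl. Algebra} 3 (1973).

\bibitem{Hem} N. Hempel, Almost group theory, \emph{J. Algebra} 556 (2020).

\bibitem{Inv} M. Invitti, Lie rings in finite-dimensional theories, arXiv:2511.06068.

\bibitem{Jac} N. Jacobson, \emph{Lie Algebras}, Interscience, 1962.

\bibitem{KP} D. Kazhdan and A. Polishchuk, Almost invariant subspaces and operators, preprint, 2021.

\bibitem{M90} A. G. Myasnikov, Definable invariants of bilinear mappings, \emph{Siberian Math. J.} 31 (1990).

\bibitem{MS} A. G. Myasnikov and M. Sohrabi, $\omega$-stability and Morley rank of bilinear maps, rings and nilpotent groups, arXiv:1410.2280.

\bibitem{N89} A. Nesin, Nonassociative rings of finite Morley rank, in \emph{The Model Theory of Groups}, University of Notre Dame Press, 1989.

\bibitem{PS} A. Premet and H. Strade, Simple Lie algebras of small characteristic VI. Completion of the classification, \emph{J. Algebra} 320 (2008).

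\bibitem{Ros} R. Rosengarten, \emph{$\aleph_0$-stable Lie algebras}, Ph.D. thesis, Rutgers University, 1991.

\bibitem{Row} L. H. Rowen, Some results on the center of a ring with polynomial identity, \emph{Bull. Amer. Math. Soc.} 79 (1973).

\bibitem{Se} J.-P. Serre, \emph{A Course in Arithmetic}, Springer, 1973.

\bibitem{Sh} S. Shelah, Differentially closed fields, \emph{Israel J. Math.} 16 (1973).

\bibitem{W00} F. O. Wagner, \emph{Simple Theories}, Kluwer, 2000.

\bibitem{W20} F. O. Wagner, Dimensional groups and fields, \emph{J. Symb. Log.} 85 (2020).

\bibitem{Z82} B. I. Zilber, Uncountably categorical nilpotent groups and Lie algebras, 1982.

\end{thebibliography}

\end{document}
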